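\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\K}{\mathscr{K}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Barycenter technique for the $H$-system]{Barycenter technique for the $H$-system:\\ a converse to Wente's uniqueness theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

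\begin{abstract}
Let $M$ be a compact connected Riemann surface with nonempty boundary. We prove that the $H$-system $\Delta u=2u_x\wedge u_y$ has a nonzero solution vanishing on $\partial M$ whenever $M$ is not a disc. This is the converse of Wente's uniqueness theorem, and the analogue for $H$-systems of the Bahri--Coron theorem. On every closed Riemann surface of positive genus we obtain a solution which is neither constant nor a branched covering of a unit sphere. Nothing is assumed about the conformal type, and the energy of the solution is bounded explicitly by means of one annulus in $M$. The proof uses the barycenter method, with bubbles rotated so that their interaction becomes the Fej\'er kernel.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected Riemann surface with smooth, possibly empty, boundary. We study maps $u:M\to\R^3$ which solve the $H$-system
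\begin{equation}\label{eq:H}
\Delta u=2\,u_x\wedge u_y\ \text{ in }M,\qquad u=0\ \text{ on }\partial M.
\end{equation}
Here $z=x+iy$ is any holomorphic coordinate, $\Delta=\partial_x^2+\partial_y^2$, and $\wedge$ is the cross product. The system with $2H$ in place of $2$, for a constant $H\ne0$, reduces to this one by scaling. Its conformal solutions parametrize surfaces of constant mean curvature. The basic solution is the inverse stereographic projection
\begin{equation}\label{Pi}
\Pi(\zeta):=\frac{(2\zeta_1,\,2\zeta_2,\,|\zeta|^2-1)}{1+|\zeta|^2},\qquad \zeta=\zeta_1+i\zeta_2 .
\end{equation}
If $\partial M\neq\emptyset$, we call $u=0$ the \emph{trivial} solution. If $M$ is closed, the \emph{trivial} solutions are the maps $\Pi\circ f+c$, where $f:M\to\widehat\C$ is holomorphic, possibly constant, and $c\in\R^3$.
\medskip

When $M$ is simply connected, every solution is trivial. For the disc this is the uniqueness theorem of Wente \cite{W75}, and for the sphere it is the classification of Brezis and Coron \cite{BC85}. Wente also showed in \cite{W75} that nontrivial solutions exist on doubly connected plane domains, which are conformally round annuli.

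These results parallel those for $-\Delta u=u^{\frac{n+2}{n-2}}$ with zero boundary values. That equation has no positive solution on a star-shaped domain and has a radial one on an annulus. Coron \cite{Coron} solved it on domains with a small hole, and Bahri and Coron \cite{BahriCoron} solved it on every domain with nontrivial $\Z_2$-homology. The analogy between the two problems is developed in \cite{BC84,BC85,Struwe}. It leads to the question whether \eqref{eq:H} has a nontrivial solution on \emph{every} multiply connected domain.

The closest earlier result is due to Takahashi \cite{Tak}, who found nontrivial solutions on multiply connected plane domains under additional conditions on their conformal type. Ge \cite{Ge} studied the related variational problem for the best constant in Wente's inequality, which has different boundary conditions. Isobe \cite{Isobe} and Chanillo and Malchiodi \cite{CM} analysed the energy of concentrating solutions. On closed surfaces, the immersions of Wente \cite{W86} and Kapouleas \cite{Kap} are nontrivial solutions, but their conformal type is not prescribed. To the best of our knowledge, the question has remained open for an arbitrary conformal type as soon as a plane domain has three boundary components. We answer it for all compact Riemann surfaces.

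\begin{theorem}\label{thm:main}
Let $M$ be a compact connected Riemann surface, with or without boundary, which is not simply connected. Then \eqref{eq:H} has a smooth nontrivial solution.

More precisely, suppose that the interior of $M$ contains an annulus biholomorphic to $\{e^{-\ell}<|z|<e^{\ell}\}$ whose core curve is nonzero in $H_1(M;\Q)$. Then there is a nontrivial solution with
\[
\int_M|\nabla u|^2\le 8\pi\Big(3+\frac{200}{\ell}\Big).
\]
\end{theorem}

Together with Wente's theorem, this gives the following characterization.

\begin{corollary}
Let $\Omega\subset\R^2$ be a smooth bounded domain and $H\neq0$. The problem $\Delta u=2H\,u_x\wedge u_y$ in $\Omega$, $u=0$ on $\partial\Omega$, has a nonzero solution if and only if $\Omega$ is not simply connected.
\end{corollary}

\begin{remark}
The energy bound does not involve the genus or the number of boundary components, and we have not optimized its constants. Solutions come in $SO(3)$-orbits, and the theorem provides one such orbit.
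\end{remark}

Our starting point is the work of Mazumdar and Ndiaye \cite{MazNdi} on the higher order $Q$-curvature equation. There, a single bubble pays an energy cost (the mass term) of unknown sign. For $k$ bubbles, the attraction between them outweighs this cost once $k$ is large, and the barycenter argument turns the resulting strict inequality into a solution. This mechanism goes back to Bahri and Coron \cite{BahriCoron}, Bahri \cite{Bahri} and Bahri and Brezis \cite{BahriBrezis}. See Mayer and Ndiaye \cite{MayNdi} and Chen and Ma \cite{ChenMa} for other applications.

In those works the attraction comes from a positive Green's function. Nothing of this kind is available for \eqref{eq:H}. A bubble centred at $\xi$ carries a rotation, which we encode in a null vector $v\in\C^3$. The interaction of two bubbles is proportional to
\begin{equation}\label{eq:int-intro}
-\re\frac{v\cdot v'}{(\xi-\xi')^2}.
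\end{equation}
It has no sign, and it vanishes when the two rotations agree.
\medskip

We now describe the proof. It departs from the scalar argument in three places.

First, we take $v$ to be a holomorphic function of the centre, which spins $N$ times as the centre goes round the annulus. The pole in \eqref{eq:int-intro} then cancels, and what remains on the unit circle is the Fej\'er kernel of order $N$. This kernel is nonnegative and positive definite. For $2N$ bubbles and $N$ large, it dominates the cost of the boundary condition, wherever the bubbles are on the circle.

Second, the convexity inequalities which control colliding positive bubbles are not available for vector-valued maps. We avoid collisions by letting each bubble travel on its own circle. The barycenters are then ordered, and the induction on the number of bubbles produces a factor $k$. We therefore use rational homology.

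Third, Palais--Smale sequences may contain bubbles of any degree and, on a closed surface, nonconstant trivial solutions. All of these have energy in $8\pi\Z$. The only information we need from them is one circle-valued selection map, which Abel's theorem provides.
\medskip

Section \ref{sec:prelim} contains the variational setting and the compactness lemma. The bubbles are defined in Section \ref{sec:bubbles}, and their interactions are estimated in Section \ref{sec:int}. Section \ref{sec:energy} gives the energy of a sum of bubbles. Theorem \ref{thm:main} is proved in Section \ref{sec:top}. Appendix \ref{app} establishes the continuity of the selection map.

\section{Notation and preliminaries}\label{sec:prelim}

We fix a smooth conformal metric on $M$, with area element $dA$. On $\C^3$, the dot denotes the complex \emph{bilinear} product and $|\cdot|$ the Hermitian norm. A \emph{divisor} is a finite, possibly empty, sum of Dirac masses at points of $M$, with repetitions allowed. Its degree is its total mass.

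If $\partial M\ne\emptyset$, let $\cH:=H^1_0(M;\R^3)$. If $M$ is closed, let $\cH$ be the space of $H^1$ maps with mean zero, and identify any $H^1$ map with its translate in $\cH$. In both cases $\langle u,w\rangle:=\int_M\nabla u\cdot\nabla w\,dA$ and $\|u\|^2:=\langle u,u\rangle$. For smooth maps in $\cH$ put
\[
\cV(u,w,\phi):=\frac12\int_M u\cdot(w_x\wedge \phi_y+\phi_x\wedge w_y)\,dx\,dy,\qquad V(u):=\cV(u,u,u).
\]
The integrand is a globally defined $2$-form. By Stokes' theorem $\cV$ is symmetric, and on a closed surface it is unchanged when constants are added to its arguments. For a smooth real function $\psi$, the antisymmetry of the triple product gives
\begin{equation}\label{eq:cube}
V(\psi u)=\int_M\psi^3\,u\cdot(u_x\wedge u_y)\,dx\,dy=\cV(\psi^3u,u,u).
\end{equation}

We use the following known results on the unit disc $\mathbb D$.

\begin{proposition}\label{prop:known}
\begin{enumerate}
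\item[(a)] \cite{W69,BC84} One has $|V(u)|\le C\|\nabla u\|_{L^2}^3$ for $u\in C_c^\infty(\mathbb D;\R^3)$.
\item[(b)] \cite{W69} Every weak solution $u\in H^1(\mathbb D;\R^3)$ of $\Delta u=2u_x\wedge u_y$ is smooth in $\mathbb D$.
\item[(c)] \cite{BC85} Let $(u_m)$ be bounded in $H^1_0(\mathbb D;\R^3)$, with $\Delta u_m-2\,\partial_xu_m\wedge\partial_yu_m\to0$ in $H^{-1}$. Then, along a subsequence, $\int_{\mathbb D}|\nabla u_m|^2\to8\pi j$ for an integer $j\ge0$.
\end{enumerate}
\end{proposition}

Part (c) is the energy identity in the bubble decomposition of \cite{BC85}, combined with the classification of bubbles proved there.

Take smooth functions $\psi_j$, supported in coordinate discs or half-discs, with $\sum\psi_j^3=1$. Then $V(u)=\sum V(\psi_ju)$ by \eqref{eq:cube}. By (a), conformal invariance and Poincar\'e's inequality, $|V(u)|\le C\|u\|^3$. Hence $\cV$ extends to a bounded symmetric trilinear form on $\cH$, and the functional
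\[
I(u):=\tfrac12\|u\|^2+\tfrac23V(u),\qquad I'(u)\phi=\langle u,\phi\rangle+2\cV(u,u,\phi),
\]
is smooth. Its critical points are the weak solutions of \eqref{eq:H}. They are smooth on $M$ by (b), because odd reflection across the boundary preserves the equation. A trivial solution $\Pi\circ f+c$ has $\|u\|^2=8\pi\deg f$.

\begin{lemma}[Global compactness]\label{lem:compact}
Let $(u_m)$ be bounded in $\cH$, with $I'(u_m)\to0$. Along a subsequence, $u_m$ converges weakly to a solution $u$ of \eqref{eq:H}, and
\[
|\nabla u_m|^2dA\rightharpoonup|\nabla u|^2dA+8\pi D
\]
as measures on $M$, for some divisor $D$.
\end{lemma}

\begin{proof}
Let $u$ be the weak limit of a subsequence, and put $w_m:=u_m-u$. For every $\phi\in\cH$,
\begin{equation}\label{eq:weak}
\cV(\phi,w_m,\cdot)\to0\quad\text{in }\cH^*.
\end{equation}
Indeed, if $\phi$ is smooth, symmetry bounds this norm by $C\|\nabla\phi\|_\infty\|w_m\|_{L^2}$, and the general case follows by density. In particular $I'(w_m)\phi\to0$ for each $\phi$. Since
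\[
I'(u_m)=I'(u)+I'(w_m)+4\cV(u,w_m,\cdot),
\]
we obtain first $I'(u)=0$ and then $I'(w_m)\to0$ in $\cH^*$. We may assume that $|\nabla w_m|^2dA\rightharpoonup\nu$. Then $|\nabla u_m|^2dA\rightharpoonup|\nabla u|^2dA+\nu$.

Let $\psi\ge0$ be smooth. Test $I'(w_m)$ with $\psi^3w_m$, and use \eqref{eq:cube} together with $w_m\to0$ in $L^2$. This gives
\[
\int_M\psi^3\,d\nu=-2\lim V(\psi w_m)\le C\Big(\int_M\psi^2\,d\nu\Big)^{3/2}.
\]
As in Lions \cite{Lions}, every closed set therefore has measure $0$ or at least $C^{-2}$. So $\nu$ is a finite sum of atoms.

Let $p$ be an atom. Choose a coordinate disc or half-disc $B$ around $p$ whose closure contains no other atom. Choose cut-off functions $\psi,\widetilde\psi$ such that $\psi=1$ near $p$, $\psi w_m\in H^1_0(B)$, $\widetilde\psi=1$ near $\overline B$, and $\supp\widetilde\psi$ contains no other atom. Then $\|(\widetilde\psi-\psi)w_m\|\to0$. Also $I'(\widetilde\psi w_m)=I'(w_m)$ on $H^1_0(B)$. Hence $I'(\psi w_m)\to0$ in $H^{-1}(B)$. The interior of $B$ is conformally a disc, so Proposition \ref{prop:known}(c) gives $\nu(\{p\})=\lim\|\psi w_m\|^2\in8\pi\Z$.
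\end{proof}

We shall work with the quotient
\begin{equation}\label{def:J}
J(u):=\frac{\|u\|^6}{32\pi\,V(u)^2}\qquad\text{on}\qquad\cS:=\{u\in\cH:\|u\|=1,\ V(u)<0\}.
\end{equation}
It is bounded below by a positive constant. On each sublevel set its gradient is bounded and Lipschitz. Hence the negative gradient flow $\eta_\tau$ of $J$ on $\cS$ exists for all $\tau\ge0$.

For $u\in\cS$ put $\widehat u:=-u/(2V(u))$. Then
\begin{equation}\label{eq:hat}
\|\widehat u\|^2=8\pi J(u),\qquad I'(\widehat u)u=0,\qquad I'(\widehat u)\phi=\frac{\cV(u,u,\phi)}{2V(u)^2}\quad\text{for }\phi\perp u .
\end{equation}
Thus a Palais--Smale sequence $(u_m)$ for $J$ gives a bounded sequence $(\widehat u_m)$ with $I'(\widehat u_m)\to0$.

\section{Bubbles and cut-off estimate}\label{sec:bubbles}

From now on we fix an annulus in the interior of $M$ and identify it holomorphically with $\mathcal A:=\{e^{-\ell}<|z|<e^{\ell}\}\subset\C$. Let $\chi(z):=\chi_0(\log|z|)$, where $\chi_0\in C_c^\infty(-\ell,\ell)$ is even and
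\begin{equation}\label{eq:chi}
\chi_0=1\ \text{ on }[-\ell/2,\ell/2],\qquad\int_0^\ell\chi_0'(s)^2\,ds\le\frac3\ell .
\end{equation}

Let $\mathcal C:=\{v\in\C^3\setminus\{0\}:v\cdot v=0\}$, and let $e_1,e_2,e_3$ be the standard basis of $\R^3$. Every $v\in\mathcal C$ can be written uniquely as $v=\lambda R(e_1+ie_2)$, with $\lambda=|v|/\sqrt2$ and $R\in SO(3)$. Both $\lambda$ and $R$ depend continuously on $v$. For $\xi\in\C$ we define the bubble
\begin{equation}\label{def:U}
U_{\xi,v}(z):=R\Big(\Pi\Big(\frac{z-\xi}{\lambda}\Big)-e_3\Big)=\frac{2\re\big(v\,\overline{(z-\xi)}\big)-2\lambda^2Re_3}{\lambda^2+|z-\xi|^2}.
\end{equation}
The map $U=U_{\xi,v}$ solves $\Delta U=2U_x\wedge U_y$ on $\C$. Direct computation gives
\begin{equation}\label{eq:Ubounds}
|U|^2=\frac{4\lambda^2}{\lambda^2+|z-\xi|^2},\qquad|\Delta U|=|\nabla U|^2=\frac{8\lambda^2}{(\lambda^2+|z-\xi|^2)^2},
\end{equation}
and
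\begin{equation}\label{eq:Uenergy}
\int_\C|\nabla U|^2=8\pi,\qquad\int_\C U\cdot(U_x\wedge U_y)=-4\pi .
\end{equation}

Let $\Sigma_k:=\{a\in[0,1]^k:\sum a_i=1\}$. Consider distinct points $\xi_1,\dots,\xi_k$ with $|\log|\xi_i||\le\ell/4$, vectors $v_1,\dots,v_k\in\mathcal C$, and weights $a\in\Sigma_k$. For small $\mu>0$ put
\begin{equation}\label{def:w}
U_i:=U_{\xi_i,\mu v_i},\qquad w:=\sum_{i=1}^ka_iU_i,\qquad h(z):=\sum_{i=1}^k\frac{a_iv_i}{z-\xi_i}.
\end{equation}
We regard $\chi w$, extended by zero, as an element of $\cH$. In Sections \ref{sec:bubbles}--\ref{sec:energy}, error terms refer to $\mu\to0$ with $k$ fixed. They are uniform for $a\in\Sigma_k$ and for $(\xi_i,v_i)_i$ in a compact set of data as above. By \eqref{def:U},
\begin{equation}\label{eq:far}
U_i=2\mu\re\frac{v_i}{z-\xi_i}+O(\mu^2)\quad\text{in }C^2_{\mathrm{loc}}(\C\setminus\{\xi_i\}).
\end{equation}

\begin{lemma}\label{lem:cut}
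We have
\begin{align*}
\|\chi w\|^2&=\int_\C|\nabla w|^2+4\mu^2\int_\C|\nabla\chi|^2|\re h|^2+O(\mu^3),\\
V(\chi w)&=\int_\C w\cdot(w_x\wedge w_y)+O(\mu^3).
\end{align*}
\end{lemma}

\begin{proof}
On $\{\chi\ne1\}$, \eqref{eq:Ubounds} gives
\[
|w|\le \frac{C\mu}{1+|z|},\qquad|\nabla w|\le \frac{C\mu}{(1+|z|)^{2}},\qquad|\Delta w|\le \frac{C\mu^2}{(1+|z|)^{4}}.
\]
The second formula now follows from \eqref{eq:cube}. For the first, integrate by parts:
\[
\|\chi w\|^2=\int|\nabla\chi|^2|w|^2-\int\chi^2w\cdot\Delta w=\int|\nabla\chi|^2|w|^2+\int|\nabla w|^2+O(\mu^3).
\]
Then use \eqref{eq:far} on the support of $\nabla\chi$.
\end{proof}

The term containing $\nabla\chi$ plays the role of the mass. It is nonnegative, so it works against us.

\section{Interaction estimates}\label{sec:int}

Expansions of the following type appear in \cite{Isobe,CM}. We prove the form we need.

\begin{lemma}\label{lem:int}
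For $i\ne j$,
\begin{equation}\label{eq:two}
\int_\C\nabla U_i\cdot\nabla U_j=-8\pi\mu^2\re\frac{v_i\cdot v_j}{(\xi_i-\xi_j)^2}+O(\mu^3|\log\mu|).
\end{equation}
For distinct $i,j,l$,
\begin{equation}\label{eq:three}
\int_\C|U_i|\,|\nabla U_j|\,|\nabla U_l|=O(\mu^3|\log\mu|).
\end{equation}
\end{lemma}

\begin{proof}
Write $\mu v_i=\lambda R(e_1+ie_2)$. The left side of \eqref{eq:two} equals $-\int\Delta U_i\cdot U_j$, and
\[
-\Delta U_i=\lambda^{-2}R\,\Gamma\Big(\frac{z-\xi_i}{\lambda}\Big),\qquad\Gamma(\zeta):=\frac{8\,\Pi(\zeta)}{(1+|\zeta|^2)^2}.
\]
We have $\int_\C\Gamma=0$. For $b=1,2$,
\[
\int_\C\zeta_b\,\Gamma=e_b\int_\C\frac{8|\zeta|^2}{(1+|\zeta|^2)^3}=4\pi e_b .
\]
Let $B$ be the disc of radius $|\xi_i-\xi_j|/2$ about $\xi_i$. By \eqref{eq:Ubounds}, the integral of $\Delta U_i\cdot U_j$ outside $B$ is $O(\mu^3)$. Inside $B$ we have $\|U_j\|_{C^2(B)}=O(\mu)$ and
\[
\int_B\Delta U_i=O(\mu^2),\qquad-\int_B(z-\xi_i)_b\,\Delta U_i=4\pi\lambda Re_b+O(\mu^2),
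\]
\[
\int_B|z-\xi_i|^2|\Delta U_i|=O(\mu^2|\log\mu|).
\]
Taylor's formula for $U_j$ at $\xi_i$ therefore gives
\[
\int_\C\nabla U_i\cdot\nabla U_j=4\pi\lambda\big(Re_1\cdot\partial_xU_j+Re_2\cdot\partial_yU_j\big)(\xi_i)+O(\mu^3|\log\mu|).
\]
Put $\beta:=-2\mu v_j/(\xi_i-\xi_j)^2$. By \eqref{eq:far}, $\partial_xU_j(\xi_i)=\re\beta+O(\mu^2)$ and $\partial_yU_j(\xi_i)=\re(\sqrt{-1}\,\beta)+O(\mu^2)$. The main term is thus $4\pi\re(\mu v_i\cdot\beta)$, which proves \eqref{eq:two}.

For \eqref{eq:three}, near each of the three centres two factors are $O(\mu)$ and the third has integral $O(\mu|\log\mu|)$. Away from the centres the integrand is $O(\mu^3(1+|z|)^{-5})$.
\end{proof}

We now choose the rotations. Set
\begin{equation}\label{def:N}
N:=\lceil100/\ell\rceil,\qquad k_\star:=2N,
\end{equation}
and define, for $\xi\ne0$,
\begin{equation}\label{def:v}
v(\xi):=\xi\,\Big(\frac{\xi^{-N}-\xi^N}2,\ \sqrt{-1}\,\frac{\xi^{-N}+\xi^N}2,\ 1\Big).
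\end{equation}
Multiplying out, we find
\[
v(\xi)\cdot v(\xi')=-\frac{\xi\xi'\,(\xi^N-\xi'^N)^2}{2(\xi\xi')^N}.
\]
In particular $v(\xi)\in\mathcal C$, and
\begin{equation}\label{eq:fejer}
-\frac{v(\xi)\cdot v(\xi')}{(\xi-\xi')^2}=\frac12\,\mathcal K\Big(\frac{\xi}{\xi'}\Big),\qquad\mathcal K(\rho):=\sum_{|m|<N}(N-|m|)\rho^m .
\end{equation}
The right side is continuous across the diagonal. For $|\rho|=1$ it involves the Fej\'er kernel $\mathcal K(\rho)=|1+\rho+\dots+\rho^{N-1}|^2\ge0$.

From now on $v_i:=v(\xi_i)$. For $\xi=(\xi_1,\dots,\xi_k)$ with $|\log|\xi_i||\le\ell/4$, and $a\in\Sigma_k$, define
\begin{equation}\label{def:gM}
g_{ij}(\xi):=\frac12\re\mathcal K\Big(\frac{\xi_i}{\xi_j}\Big),\qquad\mathfrak M(\xi,a):=\frac1{2\pi}\int_\C|\nabla\chi|^2|\re h|^2 .
\end{equation}
These functions are defined and continuous even when some of the $\xi_i$ coincide. Let $\bar a:=(1/k,\dots,1/k)$. The next estimate is the heart of the proof.

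\begin{proposition}[Interaction dominates mass]\label{prop:dominate}
Let $k=k_\star$ and $|\xi_1|=\dots=|\xi_k|=1$. Then
\[
k^2\,\mathfrak M(\xi,\bar a)<\sum_{i\ne j}g_{ij}(\xi).
\]
\end{proposition}

\begin{proof}
Put $p_m:=\sum_i\xi_i^m$ for $m\in\Z$, and
\[
\mathcal F:=\sum_{i,j}\mathcal K(\xi_i/\xi_j)=\sum_{|m|<N}(N-|m|)\,|p_m|^2 .
\]
The term $m=0$ gives $\mathcal F\ge Nk^2=2kN^2$. Since $\mathcal K(1)=N^2$,
\begin{equation}\label{eq:gain}
\sum_{i\ne j}g_{ij}=\tfrac12(\mathcal F-kN^2)\ge\tfrac14\mathcal F>0 .
\end{equation}

We next bound the mass by $\mathcal F$. Let $b_m:=\sum_iv(\xi_i)\xi_i^{m-1}\in\C^3$. By \eqref{def:v},
\begin{equation}\label{eq:bm}
|b_m|^2=|p_m|^2+\tfrac12|p_{m-N}|^2+\tfrac12|p_{m+N}|^2 .
\end{equation}
With $a=\bar a$ we have $kh=\sum_{m\ge1}b_mz^{-m}$ for $|z|>1$, and $kh=-\sum_{m\le0}b_mz^{-m}$ for $|z|<1$. Apply Parseval's identity on the circles $|z|=e^s$ with $\ell/2\le|s|\le\ell$, and use \eqref{eq:chi}. This gives
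\begin{equation}\label{eq:mass1}
k^2\,\mathfrak M(\xi,\bar a)\le\frac3\ell\sum_{m\in\Z}e^{-\ell|m|}|b_m|^2 .
\end{equation}

We now use Wiener's classical majorant argument. Since $\mathcal K\ge0$ on the unit circle, for every $n\in\Z$ we have
\begin{equation}\label{eq:wiener}
\sum_m(N-|m|)_+\,|p_{m+n}|^2=\sum_{i,j}\mathcal K(\xi_i/\xi_j)\,(\xi_i/\xi_j)^n\le\mathcal F .
\end{equation}
The functions $m\mapsto(N-|m-lN|)_+$, $l\in\Z$, add up to $N$. On the support of the $l$-th one, $e^{-\ell|m|}\le e^{-\ell N(|l|-1)_+}$. Since $\ell N\ge100$, \eqref{eq:wiener} yields
\[
\sum_me^{-\ell|m|}|p_{m+n}|^2\le\frac{\mathcal F}N\sum_{l\in\Z}e^{-\ell N(|l|-1)_+}\le\frac{4\mathcal F}N
\]
for every $n\in\Z$. Use this with $n=0,\pm N$ in \eqref{eq:bm} and \eqref{eq:mass1}. We obtain
\[
k^2\,\mathfrak M(\xi,\bar a)\le\frac{24}{\ell N}\mathcal F<\frac14\mathcal F ,
\]
and \eqref{eq:gain} completes the proof.
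\end{proof}

\section{Energy expansion}\label{sec:energy}

For $a\in\Sigma_k$ put
\[
J_\infty(a):=\frac{(\sum a_i^2)^3}{(\sum a_i^3)^2}.
\]
By H\"older's inequality, $J_\infty(a)$ is at most the number of nonzero $a_i$. Moreover $J_\infty(a)=k$ only at $a=\bar a$.

\begin{proposition}\label{prop:energy}
Let $w$ be as in \eqref{def:w}, with $v_i=v(\xi_i)$. For small $\mu$ we have $V(\chi w)<0$, and
\begin{equation}\label{eq:expansion}
J\Big(\frac{\chi w}{\|\chi w\|}\Big)=J_\infty(a)\big(1+3\mu^2\,\mathcal R(\xi,a)+o(\mu^2)\big),
\end{equation}
where
\[
\mathcal R(\xi,a):=\frac{\mathfrak M(\xi,a)+\sum_{i\ne j}a_ia_jg_{ij}}{\sum a_i^2}-\frac{2\sum_{i\ne j}a_i^2a_jg_{ij}}{\sum a_i^3}.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:two} and \eqref{eq:fejer}, $\int\nabla U_i\cdot\nabla U_j=8\pi\mu^2g_{ij}+o(\mu^2)$ for $i\ne j$. Lemma \ref{lem:cut} and \eqref{eq:Uenergy} then give
\[
\|\chi w\|^2=8\pi\Big[\sum a_i^2+\mu^2\Big(\mathfrak M+\sum_{i\ne j}a_ia_jg_{ij}\Big)\Big]+o(\mu^2).
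\]
The bubbles decay fast enough for $\cV$, taken over $\C$, to be symmetric on them. For $i\ne j$, the equation for $U_i$ gives
\[
\cV(U_j,U_i,U_i)=\frac12\int_\C U_j\cdot\Delta U_i=-4\pi\mu^2g_{ij}+o(\mu^2).
\]
The terms with three distinct indices are $o(\mu^2)$ by \eqref{eq:three}. Hence
\[
-V(\chi w)=4\pi\Big[\sum a_i^3+3\mu^2\sum_{i\ne j}a_i^2a_jg_{ij}\Big]+o(\mu^2).
\]
Substituting both expansions in \eqref{def:J} proves \eqref{eq:expansion}.
\end{proof}

We now put each bubble on its own circle. Let $\T:=\R/2\pi\Z$ and
\[
\mathcal P_k:=\{s\in\R^k:0<s_1<\dots<s_k<\ell/4\}.
\]
For $s\in\mathcal P_k$ and small $\mu$, define the continuous map
\begin{equation}\label{def:F}
F_{k,s,\mu}:\T^k\times\Sigma_k\to\cS,\qquad(t,a)\mapsto\frac{\chi w}{\|\chi w\|},\qquad\text{where }\xi_j=e^{s_j+\sqrt{-1}\,t_j}.
\end{equation}
The centres stay uniformly apart as $t$ varies, so all the preceding estimates are uniform on $\T^k\times\Sigma_k$.

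\begin{corollary}\label{cor:energy}
\begin{enumerate}
\item[(i)] Let $k\ge1$ and $F=F_{k,s,\mu}(t,a)$. As $\mu\to0$,
\[
J(F)\to J_\infty(a),\qquad\|F\|_{L^2}\to0,\qquad|\nabla F|^2dA\rightharpoonup\frac{\sum a_i^2\delta_{\xi_i}}{\sum a_i^2}.
\]
The convergence is uniform in $(t,a)$ and locally uniform in $s\in\mathcal P_k$.
\item[(ii)] Let $k=k_\star$. There is $s\in\mathcal P_k$ such that, for all small $\mu$,
\[
\max_{\T^k\times\Sigma_k}J\circ F_{k,s,\mu}<k .
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) follows from \eqref{eq:expansion}, \eqref{eq:Ubounds} and \eqref{eq:Uenergy}. For (ii), note that
\[
\mathcal R(\xi,\bar a)=\frac1k\Big(k^2\,\mathfrak M(\xi,\bar a)-\sum_{i\ne j}g_{ij}(\xi)\Big).
\]
By Proposition \ref{prop:dominate}, this is negative on the compact set $\{|\xi_1|=\dots=|\xi_k|=1\}$. The function $\mathcal R$ is continuous, including where centres coincide. Hence there are $c>0$, a point $s\in\mathcal P_k$ close to $0$, and an open neighbourhood $\mathcal U$ of $\bar a$ such that $\mathcal R\le-c$ for all $t\in\T^k$ and $a\in\mathcal U$.

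Fix this $s$. For $a\in\mathcal U$, \eqref{eq:expansion} gives $J\le k(1-3c\mu^2+o(\mu^2))<k$. Outside $\mathcal U$ we have $\max J_\infty<k$, and (i) applies.
\end{proof}

\section{Existence via the Bahri--Coron argument}\label{sec:top}

Suppose that $M$ is not simply connected. Then its interior contains a simple closed curve which is nonzero in $H_1(M;\Q)$. One can take a nonseparating curve if the genus is positive, and a curve parallel to a boundary component otherwise. A tubular neighbourhood of it is an annulus as in Theorem \ref{thm:main}. Let $\mathcal A$ be any such annulus.

Choose a smooth map $\theta:M\to\mathbb S^1\subset\C$ whose degree $q$ on the core of $\mathcal A$ is nonzero. If $M$ is closed, Hodge theory allows us to choose $\theta$ so that its local arguments are harmonic functions, and we do so. For a divisor $D=\sum\delta_{x_i}$, write $\theta(D):=\prod\theta(x_i)$.

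Throughout this section we assume, aiming at a contradiction, that
\begin{equation}\label{hyp}
\text{every solution of \eqref{eq:H} with }\|u\|^2\le8\pi\big(k_\star+\tfrac12\big)\text{ is trivial.}
\end{equation}

We first describe the critical points at infinity. Let $\mathscr Y$ be the space of pairs $(u,\nu)$, where $u\in\cH$, $\|u\|\le1$, and $\nu$ is a probability measure on $M$. We give it the distance
\[
\|u-u'\|_{L^2}+\sup\Big\{\int\phi\,d(\nu-\nu'):\ |\phi|\le1,\ \operatorname{Lip}\phi\le1\Big\}.
\]
It is a compact metric space. The map $\mathfrak j:\cS\to\mathscr Y$, $\mathfrak j(u):=(u,|\nabla u|^2dA)$, is Lipschitz.

For $k\ge1$, let $\K_k\subset\mathscr Y$ consist of the points
\begin{equation}\label{def:K}
[u,D]:=\Big(\frac u{\sqrt{8\pi k}},\ \frac{|\nabla u|^2dA+8\pi D}{8\pi k}\Big),
\end{equation}
where $u\in\cH$ is a trivial solution, $D$ is a divisor, and $\|u\|^2+8\pi\deg D=8\pi k$.

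\begin{lemma}[Selection map]\label{lem:selection}
The set $\K_k$ is compact. There are $\varrho>0$ and a continuous map
\[
\Theta:\{y\in\mathscr Y:\dist(y,\K_k)<2\varrho\}\to\mathbb S^1
\]
such that $\Theta([0,D])=\theta(D)$ for every divisor $D$ of degree $k$.
\end{lemma}

\begin{proof}
If $\partial M\neq\emptyset$, then $\K_k$ is homeomorphic to the symmetric product $M^k/\mathfrak S_k$, on which $\theta(D)$ is continuous. If $M$ is closed, we show in Appendix \ref{app} that $\K_k$ is compact and that $[0,D]\mapsto\theta(D)$ extends to a continuous map $\K_k\to\mathbb S^1$. In either case, extend this map to a continuous map $\mathscr Y\to\C$ by Tietze's theorem, and divide by its modulus near $\K_k$.
\end{proof}

\begin{lemma}\label{lem:PS}
Assume \eqref{hyp}. Let $u_m\in\cS$ satisfy $J(u_m)\to c\le k_\star+\frac12$ and $\nabla J(u_m)\to0$. Then $c$ is a positive integer, and $\dist(\mathfrak j(u_m),\K_c)\to0$.
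\end{lemma}

\begin{proof}
By \eqref{eq:hat}, Lemma \ref{lem:compact} applies to every subsequence of $(\widehat u_m)$. It gives a solution $u$ and a divisor $D$ with $\|u\|^2+8\pi\deg D=8\pi c>0$. By \eqref{hyp} the solution $u$ is trivial, so $c$ is an integer. Along the resulting subsequence, $\mathfrak j(u_m)\to[u,D]$.
\end{proof}

Define the sublevel sets
\[
\W^k:=\{u\in\cS:J(u)<k+\tfrac12\},\qquad k\ge0 .
\]
For a given $k$, with $\varrho$ as in Lemma \ref{lem:selection}, let
\[
O':=\{u\in\cS:\dist(\mathfrak j(u),\K_k)<\varrho\},\qquad O:=\{u\in\cS:\dist(\mathfrak j(u),\K_k)<2\varrho\}.
\]
The following deformation argument is standard; compare \cite{BahriCoron} and \cite[Section 2]{ChenMa}.

\begin{proposition}[Deformation]\label{prop:deform}
Assume \eqref{hyp}, and let $1\le k\le k_\star$.
\begin{enumerate}
\item[(a)] The set $\{J<1\}$ is empty. For $k-\frac12<b<k$, the inclusion $\W^{k-1}\subset\{J<b\}$ is a homotopy equivalence.
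\item[(b)] Let $\varepsilon\in(0,\frac12)$ be sufficiently small, and put $A:=\{J<k-\varepsilon\}$. If $u\in A$, or if $u\in O'$ and $J(u)<k+\varepsilon$, then $\eta_\tau(u)\in A\cup O$ for all $\tau\ge0$.
\item[(c)] For such $\varepsilon$, there is $T>0$ with $\eta_T(\W^k)\subset A\cup O$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) A flow line in $\{J<1\}$ would contain a Palais--Smale sequence at a level in $(0,1)$, contrary to Lemma \ref{lem:PS}. By the same lemma, $\|\nabla J\|$ has a positive lower bound on $\{k-\frac12\le J\le b\}$. So the flow maps $\{J<b\}$ into $\W^{k-1}$ in a fixed time, and it preserves both sets.

(b) By Lemma \ref{lem:PS}, there is $\sigma>0$ with $\|\nabla J\|\ge\sigma$ on $\{|J-k|\le\frac12\}\setminus O'$. Let $L$ be the Lipschitz constant of $\mathfrak j$, and take $2\varepsilon<\sigma\varrho/L$. Suppose that a flow line starts in $O'\cap\{J<k+\varepsilon\}$ and leaves $O$ without having entered $A$. It then contains an arc of length at least $\varrho/L$ outside $O'$. Along this arc $J$ drops by at least $\sigma\varrho/L>2\varepsilon$, which is impossible. Since $A$ is invariant under the flow, (b) follows.

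(c) There is no Palais--Smale sequence at a level in $[k+\varepsilon,k+\frac12]$. Hence the flow maps $\W^k$ into $\{J<k+\varepsilon\}$ in a fixed time. Within a further time $3\varepsilon/\sigma^2$, each flow line meets $A\cup O'$. Now apply (b).
\end{proof}

From here on, homology has coefficients in $\Q$. We refer to \cite{Dold} for excision and for the cap and cross products. By Corollary \ref{cor:energy}(i), for small $\mu$ we have a map of pairs
\[
F_{k,s,\mu}:(\T^k\times\Sigma_k,\ \T^k\times\partial\Sigma_k)\to(\W^k,\W^{k-1}).
\]
Orient $\T^k$ and $\Sigma_k$ by the order of their coordinates and vertices, and set
\[
\omega_k:=(F_{k,s,\mu})_*\big([\T^k]\times[\Sigma_k]\big)\in H_{2k-1}(\W^k,\W^{k-1}).
\]
The set $\mathcal P_k$ is convex, and the convergence in Corollary \ref{cor:energy}(i) is uniform on segments in it. By homotopy invariance, $\omega_k$ does not depend on $s$ or on the sufficiently small parameter $\mu$.

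\begin{proposition}\label{prop:top}
Assume \eqref{hyp}. Then $\omega_k\ne0$ for $1\le k\le k_\star$.
\end{proposition}

\begin{proof}
We follow the induction of Bahri and Coron \cite{BahriCoron}, with ordered barycenters. Fix $k$ and $s\in\mathcal P_k$, and write $F=F_{k,s,\mu}$.
\smallskip

\noindent\textbf{Step 1: localization.}
Let $\Sigma'$ be the image of $\Sigma_k$ under a homothety of small ratio centred at $\bar a$. By Corollary \ref{cor:energy}(i), we can choose first $\Sigma'$, then $\varepsilon$ as in Proposition \ref{prop:deform}, and then $\mu$, so that
\begin{equation}\label{eq:loc}
F(\T^k\times\Sigma')\subset O'\cap\{J<k+\varepsilon\},\qquad F\big(\T^k\times\overline{\Sigma_k\setminus\Sigma'}\big)\subset A .
\end{equation}
For $k=1$ the simplex is a point, and the second condition is void. Thus $F$ also defines a class
\[
\widetilde\omega:=F_*\big([\T^k]\times[\Sigma_k]\big)\in H_{2k-1}(A\cup O,A).
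\]
By Proposition \ref{prop:deform}(c), $\eta_T$ maps the pair $(\W^k,\W^{k-1})$ to $(A\cup O,A)$. By Proposition \ref{prop:deform}(b) and \eqref{eq:loc}, $\eta_\tau\circ F$ is a homotopy of maps into $(A\cup O,A)$. Hence $\widetilde\omega=(\eta_T)_*\omega_k$, and it suffices to prove that $\widetilde\omega\ne0$.

Let $\alpha\in H^1(O)$ be the pull-back of the generator of $H^1(\mathbb S^1)$ by $\Theta\circ\mathfrak j$. As $\mu\to0$, $\Theta(\mathfrak j(F(t,\bar a)))$ converges uniformly to $\prod_i\theta(\xi_i)$. Since $\Sigma'$ is contractible, for small $\mu$ we have
\begin{equation}\label{eq:alpha}
F^*\alpha=q\,(\tau_1+\dots+\tau_k)\quad\text{in }H^1(\T^k\times\Sigma'),
\end{equation}
where $\tau_i$ is the class of $dt_i/2\pi$.
\smallskip

\noindent\textbf{Step 2: the case $k=1$.}
Here $A=\emptyset$ by Proposition \ref{prop:deform}(a). By \eqref{eq:alpha}, $\langle\alpha,\widetilde\omega\rangle=q\ne0$.
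\smallskip

\noindent\textbf{Step 3: the induction.}
Let $k\ge2$, and suppose that $\omega_{k-1}\ne0$. The sets $A$ and $O$ are open, so excision identifies $H_*(A\cup O,A)$ with $H_*(O,O\cap A)$. The cap product with $\alpha$ is therefore defined on $H_*(A\cup O,A)$. Let
\[
\partial:H_{2k-2}(A\cup O,A)\to H_{2k-3}(A,\W^{k-2})\cong H_{2k-3}(\W^{k-1},\W^{k-2})
\]
be the connecting map of the triple, where the isomorphism comes from Proposition \ref{prop:deform}(a). We claim that
\begin{equation}\label{eq:relation}
\partial(\alpha\frown\widetilde\omega)=\pm\,qk\,\omega_{k-1}.
\end{equation}
In what follows, $\pm$ denotes a sign which depends only on $k$ and on the conventions for the products.

By \eqref{eq:loc}, $F_*(c\times[\Sigma_k])=F_*(c\times[\Sigma'])$ in $H_*(A\cup O,A)$ for every $c\in H_*(\T^k)$. The right side comes from $H_*(O,O\cap A)$. Let $\T_i:=\{t_i=0\}\subset\T^k$, oriented by the order of the remaining coordinates. Then $\tau_i\frown[\T^k]=\pm(-1)^{i-1}[\T_i]$. Naturality of the cap product and \eqref{eq:alpha} give
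\[
\alpha\frown\widetilde\omega=\pm q\sum_{i=1}^k(-1)^{i-1}F_*\big([\T_i]\times[\Sigma_k]\big).
\]
Let $\Sigma^j:=\{a_j=0\}$ be the $j$-th face of $\Sigma_k$, oriented by the order of its vertices. At most $k-2$ weights are nonzero on $\partial\Sigma^j$, so $F(\T^k\times\partial\Sigma^j)\subset\W^{k-2}$ for small $\mu$. Hence
\begin{equation}\label{eq:double}
\partial(\alpha\frown\widetilde\omega)=\pm q\sum_{i,j=1}^k(-1)^{i+j}F_*\big([\T_i]\times[\Sigma^j]\big).
\end{equation}

On the face $\Sigma^j$, the map $F$ does not depend on $t_j$. If $j\ne i$, its restriction to $\T_i\times\Sigma^j$ therefore factors through the pair $\T^{k-2}\times(\Sigma^j,\partial\Sigma^j)$. This pair has dimension $2k-4$, so the corresponding term in \eqref{eq:double}, of degree $2k-3$, vanishes.

If $j=i$, the restriction is $F_{k-1,s',\mu}$, where $s'\in\mathcal P_{k-1}$ is obtained from $s$ by deleting $s_i$. The corresponding term is $\omega_{k-1}$, with the sign $(-1)^{2i}=1$. There are $k$ such terms, and \eqref{eq:relation} follows.

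Since $qk\ne0$ and the coefficients are rational, $\widetilde\omega\ne0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
Assume \eqref{hyp}, and let $k=k_\star$. By Corollary \ref{cor:energy}(ii), the class $\omega_k$ is represented by a map with values in $\{J<b\}$, for some $b\in(k-\frac12,k)$. By Proposition \ref{prop:deform}(a), $H_*(\{J<b\},\W^{k-1})=0$. Hence $\omega_k=0$, which contradicts Proposition \ref{prop:top}.

So \eqref{hyp} is false. There is therefore a nontrivial solution $u$, and by \eqref{def:N} it satisfies
\[
\|u\|^2\le8\pi\Big(2N+\frac12\Big)\le8\pi\Big(3+\frac{200}\ell\Big).\qedhere
\]
\end{proof}

\appendix
\section{The selection map on a closed surface}\label{app}

Let $M$ be closed. We prove that $\K_k$ is compact, and that $[0,D]\mapsto\theta(D)$ extends continuously to $\K_k$. The arguments are classical.

A point of $\K_k$ determines the pair $(u,D)$ in \eqref{def:K}. If $u\ne0$, then $u=\Pi\circ f+c$ for a unique nonconstant holomorphic map $f$, because $c$ is the centre of the image sphere. For $p\in\widehat\C$, let $f^*p$ be the divisor of $p$-points of $f$.

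The map $p\mapsto\theta(f^*p)$ is continuous on $\widehat\C$, so it has a continuous argument. Near a regular value of $f$, this argument is a sum of harmonic functions. It is thus harmonic outside a finite set, hence harmonic everywhere, hence constant. This is Abel's theorem. We may therefore define
\[
\Theta([u,D]):=\theta(f^*p)\,\theta(D),
\]
with the first factor omitted when $u=0$.

Let $[u_m,D_m]$ be a sequence in $\K_k$. We show that a subsequence converges to a point of $\K_k$, and that $\Theta$ converges along it to its value at that point. This proves both assertions.

We may assume that $\|u_m\|^2=8\pi j$ is constant and that $D_m\to D$. If $j=0$ we are done. Otherwise $u_m=\Pi\circ f_m+c_m$ with $\deg f_m=j$. Since $u_m$ has mean zero, $|c_m|\le1$, and we may assume that $c_m\to c$. By Lemma \ref{lem:compact}, along a subsequence $u_m$ converges weakly to a smooth solution $u$, and
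\[
|\nabla u_m|^2dA\rightharpoonup|\nabla u|^2dA+8\pi D'.
\]

The spherical area of $f_m$ on a set is the integral of $\frac12|\nabla u_m|^2$ over that set. Each point outside $\supp D'$ has a neighbourhood on which this area is less than $2\pi$ for large $m$. A nonconstant meromorphic function on $\C$ has spherical area at least $4\pi$. By Zalcman's rescaling lemma \cite{Zalcman}, $(f_m)$ is therefore a normal family on $M\setminus\supp D'$.

Along a subsequence, $f_m\to f$ locally uniformly there, and $u=\Pi\circ f+c$. Since $u$ is continuous, $f$ extends holomorphically to $M$. So $u$ is trivial,
\begin{equation}\label{eq:degree}
j=\deg f+\deg D',
\end{equation}
and $[u_m,D_m]\to[u,D+D']\in\K_k$.

Choose $p\notin f(\supp D')$. If $f$ is constant, then $D'\ne0$, so $f$ omits $p$ and $f^*p=0$. It remains to prove that
\begin{equation}\label{eq:divconv}
f_m^*p\to f^*p+D'.
\end{equation}
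Let $x$ be a point of multiplicity $n$ in $D'$. Take a small closed disc $B$ about $x$, and a small open spherical cap $E\supset f(B)$ with $p\notin E$. For large $m$ we have $f_m(\partial B)\subset E$. Hence $f_m|_B$ takes every value outside $E$ the same number $n_m\le j$ of times, and
\[
n_m\,(4\pi-|E|)\le\frac12\int_B|\nabla u_m|^2=4\pi n+\frac12\int_B|\nabla u|^2+o(1).
\]
If $B$ and $E$ are small enough, this gives $n_m\le n$ for large $m$.

Outside these discs, Hurwitz's theorem shows that $f_m$ has exactly $\deg f$ $p$-points for large $m$, and that they converge to $f^*p$. By \eqref{eq:degree}, equality $n_m=n$ must then hold at every point of $\supp D'$. The discs can be taken arbitrarily small, so \eqref{eq:divconv} follows. Consequently $\Theta([u_m,D_m])\to\Theta([u,D+D'])$.

\end{document}
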